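# Every fibered link in the three-sphere is real algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Benedetti–Shiota conjecture: every fibered link in $S^3$ is the link of an isolated critical point of a polynomial map $\mathbb R^4\to\mathbb R^2$. This answers Milnor's realization question in the classical dimension. We also show, in every dimension, that a rational germ to the plane with an isolated critical point can be replaced by a polynomial one with the same zero set.

## 1. Introduction

Khimshiashvili's formula and its extensions by Dutertre [Du] compute Euler characteristics of real Milnor fibres. Behind such formulas lies Milnor's question [Mi]: which fibres and fibrations actually occur?

Let $F:(\mathbb R^4,0)\to(\mathbb R^2,0)$ be a polynomial map with an isolated critical point. Its zero set meets a small sphere in an oriented link, and links of this form are called *real algebraic*. Milnor proved that they are fibered. Benedetti and Shiota [BS] conjectured the converse.

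**Previous results.** Besides links of complex plane curves, the known real algebraic links include:

- antipodally symmetric ("odd") fibered links, such as $K\#K$ for a fibered knot $K$ (Looijenga [Lo]);
- the figure-eight knot and the Borromean rings (Perron [Pe], Rudolph [Ru]);
- fibered links of germs $f\bar g$ (Pichon [Pi]);
- closures of squares of homogeneous braids, and other families given by mixed polynomials [Bo1, AS];
- closures of T-homogeneous braids, and of products of the dual Garside element with a positive band word (Bode [Bo2]).

Akbulut and King [AK] realized every link, but with the singularity isolated only within $F^{-1}(0)$. To our knowledge the conjecture has remained open.

**Theorem A.** *Every fibered link in $S^3$ is, as an oriented link, the link of an isolated critical point of a polynomial map $\mathbb R^4\to\mathbb R^2$. Hence every open book of $S^3$ is isotopic to the Milnor open book of such a map.*

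Throughout, $t=|x|$ and $X=\{0<t\le t_0\}\subset\mathbb R^n$, where $t_0$ is decreased whenever necessary. Let $\mathcal R$ be the ring of rational functions whose denominator has no zero on some such $X$.

**Theorem B.** *Let $n\ge2$. Suppose $\Phi\in\mathcal R^2$ tends to $0$ at the origin and is a submersion on $X$. Then there is a polynomial map $F:\mathbb R^n\to\mathbb R^2$ with an isolated critical point at $0$ such that $F=M\Phi$ on $X$, where $M$ is a smooth matrix function with $\det M>0$.*

We give no degree bound, and we do not assert that $F/|F|$ itself is the fibration on round spheres.

**Outline.** Theorem B (§2) uses two tools that also drive [Du]: a relative polar set and a perturbation of Lê–Iomdine type. It reduces Theorem A to a problem about rational maps. Looijenga's construction realizes anything that appears twice, at antipodal points. Our main step (§4) makes this pairing flexible enough to match any two Hopf bands of the same sign. Such a pair can then be added or removed (§5). Removal is essential, since some fibered knots are not iterated Hopf plumbings [MM]. The Giroux–Goodman theorem leaves four base cases, all antipodally symmetric (§6).

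**Results used.** An *open book* is a smooth map $g:S^3\to\mathbb C$ with regular value $0$, such that $\arg g$ is a submersion off the binding $g^{-1}(0)$. We write $g\sim g'$ if $g'$ is a smooth positive multiple of $g$.

- **(T1)** An open book of $S^3$ is determined, up to isotopy and $\sim$, by its oriented binding (Cerf, Laudenbach–Blank, Waldhausen; see the introduction of [GG]).
- **(T2)** Every fibered link in $S^3$ is obtained from the unknot by plumbing and deplumbing Hopf bands [GG, Corollary 3].
- **(T3)** Take a vector field positively transverse to the pages and positively tangent to the binding. Under Hopf plumbing, its Hopf invariant changes by an amount depending only on the sign of the band [NR, GG].
- **(S)** There is a universal $n_0$ such that every closed semialgebraic subset of $\mathbb R^4$ has the form $\bigcup_{\alpha\le n_0}\bigcap_{\beta\le n_0}\{P_{\alpha\beta}\ge0\}$ with polynomials $P_{\alpha\beta}$. This follows, on taking complements, from Bröcker's bounds for the $s$- and $t$-invariants [Br, ABR].

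We also use curve selection, Łojasiewicz inequalities and cylindrical decomposition [BCR].

## 2. Clearing denominators

The notation of this section is local to it. Multiplying $\Phi=(p,q)$ by a denominator can create critical points. The next lemma supplies a replacement for the slope $q/p$ that prevents this.

**Lemma 2.1.** *Let $E\ge2$ be even, let $J\ge0$ and $a\ge1$ be integers, and let $(y_i)$ be a nonempty finite list of convergent real power series in $s$. There are $N$ and a real polynomial $Y(h,\sigma,s^{-1})$, whose monomials $h^i\sigma^ls^{-k}$ satisfy $i\equiv1$ and $l\equiv k \pmod E$, with the following property.*

*Let $h(s),\sigma(s)$ be semialgebraic germs at $0^+$ with $s^a\le\sigma\le s$. Put $d=\min_i|h-y_i|$ and $\dot Y=s(h'Y_h+Y_s)$, where subscripts denote partial derivatives. Then, as $s\to0$:*

1. *$Y_h\ge s^N$;*
2. *if $|h|\le1/s$, then $|\dot Y|\le\big((1+o(1))d+O(s^J)\big)Y_h$;*
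3. *if $|h|\to\infty$, then $sY_s=o(Y_h)$.*

*Proof.* By Puiseux expansion, $sh'\to0$ if $h$ is bounded. If $h$ is unbounded and $|h|\le1/s$, then $|sh'|\le(1+o(1))|h|$. So $Y=h$ works for $J=0$.

For $J>0$, put $P(h)=h\prod_c(h^E-c^E)$, where $c$ runs over the distinct nonzero values $|y_i(0)|$. Put $R=PP'$. At each real zero of $P$ we have $R=0$ and $R'>0$. Let $Y_1,N_1$ be given by induction for $J-1$ and the series $R(y_i)/s$. Define
$$Y=\int_0^hP^n+T,\qquad T=\sigma^m\,Y_1\big(R(h)/s,\sigma,s^{-1}\big),$$
with $m\equiv1$ and $n\equiv0\pmod E$. The condition on monomials holds. Choose $m$ so large that $|T_h|+|sT_s|\le Cs(1+|h|)^{n_1}$ for some $C,n_1$. Then put $N=am+N_1$ and take $n\ge\max(n_1,N+J)$.

Suppose $h$ does not tend to a real zero of $P$. Then $Y_h=(1+o(1))P(h)^n$ and $sY_s=o(Y_h)$, and $d$ is bounded away from $0$. All three assertions follow.

Suppose $h\to h_0$ with $P(h_0)=0$. Then $|R(h)/s|\le1/s$. Induction gives $T_h\ge s^N$, which proves (1). It also gives
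$$\frac{|\dot T|}{T_h}\le(1+o(1))\frac{\min_i|R(h)-R(y_i)|}{R'(h)}+O(s^J)\le(1+o(1))d+O(s^J).$$
The integral contributes $P(h)^nsh'$ to $\dot Y$. If $h-h_0=O(s)$, this is $O(s^n)$, hence $O(s^J)T_h$. Otherwise $h-h_0$ has order between $0$ and $1$, and $|sh'|\le(1+o(1))d$. This proves (2). ∎

### Proof of Theorem B

**The polar set.** Write $\Phi=(p,q)$. Choose a polynomial $D$ with $D(0)=0$ and $D>0$ on $X$, such that $D\Phi$ is polynomial. Let
$$\Gamma=\{x\in X: dD\in\operatorname{span}(dp,dq)\}.$$
Near the origin $\Gamma$ misses $\Phi^{-1}(0)$, since $D$ would be constant on an arc in the intersection. On $\Gamma$ write $d\log D=A\,dp+B\,dq$. There are $c_0,c_1>0$ such that
$$|\Phi|^{c_1}\le D\le1\ \text{ on }X,\qquad D\le|\Phi|^{c_0},\quad |A|+|B|\le|\Phi|^{-c_1}\ \text{ on }\Gamma .$$

We claim that there are a constant $C$ and, for each sign of $p$, finitely many semialgebraic germs $q_i(p)$ with
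$$|B|\,\min_i|q-q_i(p)|\le C\quad\text{on }\Gamma\cap\{p\ne0\}.\tag{1}$$

By Sard's theorem, $(\Phi,D)(\Gamma)$ has dimension at most $2$. Choose a cylindrical decomposition of the $(p,q)$-plane such that, over each open cell:

- this image is a disjoint union of graphs of smooth semialgebraic functions $v$;
- $\Gamma$ is a union of manifolds on which $\Phi$ is a submersion, so that $B=\partial_q\log v$;
- each $\partial_q\log v$ has constant sign and is monotone in $q$.

Let the $q_i$ be the cell boundaries, with $0$ added to the list. Integrate in the direction in which $|\partial_q\log v|$ does not decrease. Since $|p|^{c_1}\le v\le1$, we get
$$|\partial_q\log v|\,\min_i|q-q_i|\le c_1\big|\log|p|\big|.$$
The supremum of the left side over $q$ is semialgebraic in $p$. Being $O(|\log|p||)$, it is bounded. This proves (1).

First apply the claim with $p$ and $q$ exchanged. Replace $p$ by $p-cq$, where the line $p=cq$ is tangent to none of the resulting curves. This changes neither $\Gamma$ nor $A$, and it ensures that
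$$A=O(1/|q|)\quad\text{along every arc in }\Gamma\text{ with }p/q\to0.\tag{2}$$
Now apply (1) in the new coordinates.

**The map.** Choose $e\ge2$ with $ec_0>C$, such that the bounded germs among the $q_i(p)/p$, for both signs of $p$, are power series $y_i$ in $s=|p|^{1/e}$. Put $y=q/p$ and $\sigma=sD$. Choose $a$ with $s^a\le\sigma$ on $X$, and $J$ with $|pB|\le s^{1-J}$ on $\Gamma\cap\{p\neq0\}$.

Apply Lemma 2.1 with $E=2e$. By the condition on monomials, $Y=Y(y,\sigma,s^{-1})$ is a polynomial in $y$, $D$ and $p^{\pm2}$. The polynomial $pD^e$ is divisible by both $pD$ and $D$, so $(pD^e)^{2l}Y$ is a polynomial for large $l$. Set
$$F_1=pD^e,\qquad F_2=F_1^{2l+1}Y+qD^b,$$
with $b$ large.

Then $F$ is polynomial and $dF(0)=0$. Also $F=M\Phi$, where $M$ is triangular with positive diagonal in the present coordinates. The function $F_1$ has no critical point on $X$: these could only lie on $F_1=0$, where $dF_1=D^e\,dp$. By curve selection, it remains to exclude a semialgebraic arc of critical points of $F$ tending to $0$. There are three cases.

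*The arc lies outside $\Gamma$.* Take a tangent vector $\Xi$ with $\Xi p=\Xi D=0$ and $\Xi q=1$. Then $\Xi F_1=0$ and
$$\Xi F_2=F_1^{2l+1}Y_h/p+D^b>0,$$
where the first term is $0$ if $p=0$.

*The arc lies in $\Gamma$ and $p/q\to0$.* Along it, $d\log D/d\log|q|$ tends to some $\nu>0$. By (2), $Bq\to\nu$ and $Ap\to0$. So there is $\Xi$ with $\Xi F_1=0$ and $\Xi q=1$, and it satisfies
$$\Xi p=-(e\nu+o(1))\,p/q,\qquad \Xi\log D=(\nu+o(1))/q.$$
Hence $\Xi(qD^b)>0$. If $p=0$, the other term of $\Xi F_2$ vanishes. If $p\ne0$, Lemma 2.1(3) gives $p\,\Xi Y=(1+e\nu+o(1))Y_h>0$. In both cases $\Xi F_2>0$.

*The arc lies in $\Gamma$ and $y$ is bounded.* Parametrize it by $s$. At its points, $d\log\sigma=\alpha\,dy+\beta\,d\log s$ with $\alpha=pB$. The derivative of $\log\sigma$ with respect to $\log s$ along the arc is
$$L=\alpha sy'+\beta\ge1+ec_0-o(1).$$
Therefore
$$d\log\sigma\wedge dY=(LY_h-\alpha\dot Y)\,d\log s\wedge dy.$$
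By (1) and Lemma 2.1(2), $|\alpha\dot Y|\le(C+o(1))Y_h$. So the coefficient is at least $Y_h\ge s^N$.

It follows that the coefficient of $dp\wedge dq$ in $dF_1\wedge d(F_1^{2l+1}Y)$ has absolute value at least $s^{N'}$. The coefficient in $dF_1\wedge d(qD^b)$ is $O(s^{bec_0-N'})$. Here $N'$ can be chosen independently of $b$ and of the arc. For $bec_0>2N'$ the sum is nonzero. ∎

## 3. Models and free sets

From now on $n=4$. Fix $\delta\in\{+1,-1\}$, and put $\mathcal R_{+1}=\mathcal R$ and $\mathcal R_{-1}=t\mathcal R$. Products of two elements of $\mathcal R_\delta$ lie in $\mathcal R$, and odd polynomials in them lie in $\mathcal R_\delta$.

A *projection* is a smooth map $\Pi:X\to S^3$ that restricts to an orientation-preserving diffeomorphism on each sphere $t=\text{const}$. Then $(\Pi,\log t)$ identifies $X$ with a half-cylinder. Let $\|\cdot\|_\Pi$ be the uniform $C^1$ norm for its product metric.

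**Definition.** A *$\delta$-model* is a smooth immersion $f:S^3\to\mathbb R^k\setminus\{0\}$ such that for every $\eta>0$ there are $t_0$, a projection $\Pi$ and $\rho\in\mathcal R_\delta^k$ with
$$\|\rho-f\circ\Pi\|_\Pi<\eta .$$
It *carries* the map $g:S^3\to\mathbb C$ formed by its first two coordinates.

Models are preserved by orientation-preserving diffeomorphisms of $S^3$. If $f$ is a model and $H$ is smooth and odd, then $(H\circ f,f)$ is a model, by polynomial approximation of $H$.

**Lemma 3.1.** *If a model carries an open book $g$, then its binding is real algebraic.*

*Proof.* Let $a=2$ if $\delta=1$, and $a=1$ otherwise. On the cylinder,
$$t^{-a}d(t^ag)=ag\,d\log t+dg.$$
This is surjective on the binding because $dg$ is, and elsewhere because $d\arg g\neq0$. By compactness of $S^3$, surjectivity survives uniformly $C^1$-small perturbations of $g$. So does the oriented isotopy class of the zero set on each sphere. Apply Theorem B to $t^a(\rho_1,\rho_2)$. ∎

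Let $\Omega\subset\mathbb R^3$ be open, and let $j_1,j_2:\Omega\to S^3$ be orientation-preserving embeddings with disjoint images. For $A\subset\Omega$ write $\hat A=j_1A\cup j_2A$. For a function $h$ on $\Omega$, let $h^\pm$ equal $h\circ j_1^{-1}$ on $j_1\Omega$, equal $\pm h\circ j_2^{-1}$ on $j_2\Omega$, and vanish elsewhere.

**Definition.** An open set $U\subset\Omega$ is *free* for the model $f$ if, for each $p\in U$,
$$f(j_2p)=\delta f(j_1p)\qquad\text{and}\qquad f^{-1}\{\pm f(j_1p)\}=\{j_1p,j_2p\}.$$

Put $\varphi=f\otimes f:S^3\to\mathbb R^{k^2}$. This is again an immersion.

**Lemma 3.2.** *Let $h$ be smooth with compact support in a free set $U$. Then $h^+=H\circ\varphi$ for a smooth $H$, which may be supported in any neighbourhood of $\varphi(\operatorname{supp}h^+)$. Also $h^\delta=H'\circ f$ for a smooth odd $H'$. Both statements hold with smooth parameters.*

*Proof.* The map $\varphi\circ j_1$ embeds $U$ as an open subset of $\varphi(S^3)$, so $h$ extends to a function $H$. Apply this to write $f_ah^\delta/|f|^2=H_a\circ\varphi$, and put $H'(v)=\sum_a v_aH_a(v\otimes v)$. ∎

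Consequently, for complex-valued $h$ supported in $U$,
$$(g+h^\delta,f)\ \text{ is a model, and }U\text{ is free for it.}\tag{3}$$

## 4. Enlarging a free set

Let $D\subset\Omega$ be a smooth closed ball and let $Z=\partial D$. A *contraction chart* for $D$ consists of an interior point $o$, a neighbourhood $D^+\subset\Omega$ of $D$, and coordinates
$$(\zeta,y):D^+\setminus\{o\}\xrightarrow{\ \cong\ }Z\times(-1,\infty).$$
We require that $D\setminus\{o\}=\{y\ge0\}$ and that $\zeta$ is the identity on $Z$. We also require that $c(\zeta,y)=(\zeta,y+2\pi)$ extends to a smooth embedding of $D^+$ fixing $o$.

**Proposition 4.1.** *Let a model $f$ carry $g$, and let $U$ be free. Suppose that $g\circ j_1\sim\gamma\sim\delta g\circ j_2$ for some $\gamma:\Omega\to\mathbb C$, and that $D$ has a contraction chart with $\gamma\circ c\sim\gamma$. Let $K\subset\Omega$ be compact, with*
$$K\setminus D\subset U,\qquad K\cap D\subset(U\cap Z)\times[0,2\pi).$$
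*Then some model carries a map $g'\sim g$ and has a free neighbourhood of $K$.*

The idea is to shrink $D$ by $c^m$ and fill the gap with $m$ identical shells. These shells will be the real branches of one algebraic function, so a sum over all branches is rational. They become infinitely thin as $t\to0$, except over part of $U\cap Z$, where they can therefore be told apart. Separating semialgebraic sets by square roots, as in Step 3, is an idea of Mostowski [Mo].

*Proof.* We use $\zeta,y,c$ on both copies $j_1D^+$ and $j_2D^+$.

### Step 1. The number of shells

Choose open sets $\Delta_1\Subset\Delta_2\Subset U\cap Z$ with $K\cap D\subset\Delta_1\times[0,2\pi)$. Choose $\epsilon<1/10$ with $\bar\Delta_2\times[-5\epsilon,5\epsilon]\subset U$. Put
$$W_1=\bar\Delta_1\times[-\epsilon,\epsilon],\qquad W=\Delta_2\times(-2\epsilon,2\epsilon).$$
Call a smooth function $h$ on $S^3$ *admissible* if $h\circ j_1=h\circ j_2$ on $W$. Fix an admissible $\ell$ that equals $y$ on the two collars $|y|\le4\epsilon$ and satisfies $|\ell|>4\epsilon$ elsewhere.

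Since $U$ is free, there is a polynomial $w$ on $\mathbb R^{k^2}$ with $w\circ\varphi>0$ on $\hat W_1$ and $w\circ\varphi<0$ off $\hat W$. Choose an admissible cutoff $\chi_0$, supported in $\hat W$ and equal to $1$ near $\{w\circ\varphi\ge0\}$.

Cover $\operatorname{supp}(1-\chi_0)$ by finitely many sets $V_i\cap\varphi^{-1}(B_i)$, $1\le i\le I$, as follows. The set $V_i$ is open and $\varphi$ embeds $\bar V_i$. The set $B_i=\{\varrho_i>0\}$ is an open ball, with $\varrho_i$ quadratic. The concentric closed ball $2B_i$ misses $\varphi(\partial V_i)$ and $\{w\ge0\}$.

By Lemma 3.2 and a partition of unity, every admissible function has the form
$$h=H_0(\varphi)+\sum_{i=1}^I\mathbf 1_{V_i}\,\varrho_i(\varphi)_+^2\,H_i(\varphi)\tag{4}$$
with smooth $H_i$, where $x_+=\max(x,0)$. With $n_0$ from (S), put
$$\nu=I(1+n_0^2),\qquad m=2^{\nu+1}.$$

### Step 2. The new model

Since $\gamma\circ c\sim\gamma$, a partition of unity gives a map $\gamma_0\sim\gamma$ on $D^+\setminus\{o\}$ that is $2\pi$-periodic in $y$. Let $\iota$ embed $Z\times\mathbb R/2\pi\mathbb Z$ in a Euclidean space. Let $0\le\chi_1\le1$ equal $1$ for $|y|\le4\epsilon$ and be supported in $|y|<5\epsilon$. On the two copies of $Z\times\mathbb R/2\pi\mathbb Z$ define
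$$\mathfrak f=\chi_1(y)\,(f;0,0)+(1-\chi_1(y))\,\big((\gamma_0,0,\dots,0);1,\iota\big)^\delta .$$
This is a nowhere-zero immersion. Over $\Delta_2$, its value on the second copy is $\delta$ times its value on the first.

Writing $f$ also for $(f;0,0)$, define
$$f^*=\begin{cases}f&\text{outside }\hat D,\\ \mathfrak f&\text{for }0\le y\le2\pi m,\\ f\circ c^{-m}&\text{on }c^m\hat D.\end{cases}$$
This is a smooth nowhere-zero immersion. Its first two coordinates form a map $g'\sim g$.

The open set $U'=(U\setminus D)\cup(\Delta_1\times(-\epsilon,2\pi))$ contains $K$. Take $\chi\ge0$ with compact support in $U'$ and positive on $K$. Put $G(p)=(\chi(p),\chi(p)p)$ and
$$f'=(f^*,G^\delta).$$
Then $\{\chi>0\}$ satisfies the freeness conditions for $f'$. It remains to prove that $f'$ is a model.

Take $\chi_2(y)$ equal to $1$ for $|y|\le3\epsilon$ and supported in $|y|<4\epsilon$. Define on $S^3\times\mathbb R/2\pi\mathbb Z$
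$$E(p,\vartheta)=\chi_2(y)\big(\mathfrak f(\zeta,y+\vartheta)-\mathfrak f(\zeta,y)\big).$$
We have $E=\sum_af_aE_a$, where $E_a=f_aE/|f|^2$ is admissible for each $\vartheta$ and vanishes at $\vartheta=0$. By Fourier expansion, $E$ is $C^1$-close to a finite sum
$$\sum_{a,l}f_a(p)\,c_{al}(p)\,\tau_l(\vartheta).\tag{5}$$
Here the $c_{al}$ are admissible, and the $\tau_l$ are real trigonometric polynomials with $\tau_l(0)=0$.

Below, *small* means as small as we please once the following are chosen in order: the sum (5), polynomial approximations of the $H_i$, the pair $(\rho,\Pi)$, various exponents, a constant $\kappa$, and $t_0$. Neither $m$ nor $f'$ depends on these choices.

### Step 3. Approximation by square roots

Let $h$ range over $\ell$ and the coordinates of the $c_{al}$. Replace the $H_i$ in (4) by $C^1$-close polynomials. Choose $\rho,\Pi$ with $\|\rho-f\circ\Pi\|_\Pi$ small, and put $z=\rho\otimes\rho\in\mathcal R^{k^2}$. We regard functions on $S^3$ as functions on $X$ through $\Pi$, and we write $w,\varrho_i$ for $w(z),\varrho_i(z)$.

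Since $\varphi$ is an immersion, the cylinder metric is comparable to the semialgebraic metric $|dz|^2+(dt/t)^2$. Hence every smooth semialgebraic function on $X$ is bounded, together with its differential, by a power of $1/t$.

The set $A_i=\{z\in2B_i,\ \Pi\in V_i\}$ is open and closed in $z^{-1}(2B_i)$. It is therefore semialgebraic and closed in $X$. By (S),
$$A_i\cup\{0\}=\bigcup_{\alpha\le n_0}\bigcap_{\beta\le n_0}\{P_{i\alpha\beta}\ge0\}.$$
For some even $N$, we have $\max_\alpha\min_\beta P_{i\alpha\beta}\le-2t^N$ on $z^{-1}(2B_i)\setminus A_i$.

List the functions $\varrho_i$ and $P_{i\alpha\beta}+t^N$ as $a_1,\dots,a_\nu$. For a large $M$, and then a large even $n$, put
$$r_0=\pm\sqrt{w^2+t^{2M}},\qquad b=\frac{w+r_0}2,\qquad T=\Big(\frac b{t^2}\Big)^n,\qquad\omega=b^2+t^2,$$
$$a_j^*=\frac{a_j-T}{1+T},\qquad r_j=\pm\sqrt{a_j^{*2}+t^{2M}},\qquad\sigma[a_j]=\frac12\Big(1+\frac{a_j^*}{r_j}\Big).$$
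For every choice of signs these are smooth real functions on $X$. The *principal* choice has all $r_j>0$. Define
$$\tilde h=H_0(z)+\sum_iH_i(z)\,\varrho_i^2\,\sigma[\varrho_i]\,Q_i,\qquad Q_i=1-\prod_\alpha\Big(1-\prod_\beta\sigma[P_{i\alpha\beta}+t^N]\Big).$$

We claim the following.

- **(a)** For the principal signs, $\|\tilde h-h\|_\Pi$ is small.
- **(b)** For all signs, $\omega$ and $d\omega$ are bounded, and $\tilde h,\,d\tilde h,\,r_j^{\pm1},\,dr_j$ are $O(\omega^{-N'})$ for some $N'$.
- **(c)** For the principal signs, on each set $\{w\ge\text{const}>0\}$, the functions $r_0-w$, $\omega-w^2$, $\tilde h-H_0(z)$ and $r_j-1$ (for $j\ge1$) tend to $0$ in $C^1$ as $t\to0$.

*Proof of (a).* Let $N_1$ denote exponents independent of $M$ and $n$. Since $b$ and $db$ are bounded, $d(1/(1+T))=O(t^{-2})$. Thus $a_j^*$ and $da_j^*$ are $O(t^{-N_1})$. We have $0\le\sigma[a_j]\le1$ and
$$d(a_j^*/r_j)=t^{2M}\big(da_j^*-Ma_j^*\,dt/t\big)/r_j^3 .$$
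So $d\sigma[a_j]=O(t^{-M-N_1})$ everywhere. Where $|a_j^*|\ge t^N/2$, the function $\sigma[a_j]-\mathbf 1_{a_j^*>0}$ is $O(t^{2M-N_1})$ in $C^1$.

Where $z\notin2B_i$, both $\varrho_i$ and $\varrho_i^*$ lie below a negative constant. There the $i$-th summand of $\tilde h$ is $O(t^{M-N_1})$ in $C^1$.

Where $z\in2B_i$, the function $w$ lies below a negative constant. So $T=O(t^{(2M-2)n})$ in $C^1$, and replacing $a_j^*$ by $a_j$ causes a negligible error. The estimates above then give $Q_i-\mathbf 1_{A_i}=O(t^{M-N_1})$ and $\varrho_i^2\sigma[\varrho_i]-(\varrho_i)_+^2=O(t^M)$ in $C^1$. Comparison with (4) proves (a).

*Proof of (b) and (c).* Where $|b|\le t$ we have $\omega\le2t^2$, so (b) follows from the bounds by powers of $1/t$.

Where $|b|\ge t$ we have $T\ge t^{-n}$ and $d\log T=O(1/t)$. For large $n$ this gives $a_j^*\to-1$ in $C^1$. Hence $r_j\to\pm1$ for $j\ge1$, and $\tilde h$ is bounded in $C^1$. Finally $r_0$ and $dr_0$ are bounded, and $|r_0|\ge|b|\ge\sqrt{\omega/2}$. This proves (b). With the principal signs it also gives $\sigma[a_j]\to0$, and (c) follows.

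### Step 4. The shells and the new projection

Choose complex square roots $\xi_j$ of the $r_j$, for $0\le j\le\nu$. Allowing all signs, there are $4^{\nu+1}$ *branches* $\xi$. Exactly $m$ of them are real, and these lie over the principal signs.

Put $\lambda=\kappa\omega$. By (b) there is an integer $e\geq1$ such that, for all small $\kappa>0$, the quantities $\tilde h,d\tilde h,\xi_j^{\pm1},d\xi_j$ are bounded by $\lambda^{-e}$ on every branch. Put $e'=3e(\nu+2)$ and
$$s_\xi=\sum_{j=0}^\nu\lambda^{3e(j+1)}\xi_j,\qquad\mu=\lambda^{2e'+2e+1},\qquad Y_\xi=\frac{\tilde\ell-s_\xi}{\mu}.$$
Then $s_\xi=O(\lambda)$ in $C^1$.

On a non-real branch, the first non-real $\xi_j$ is purely imaginary, and its term dominates all later ones. Hence $|\operatorname{Im}s_\xi|\ge\lambda^{e'}$. Likewise $|s_\xi-s_{\xi'}|\ge\lambda^{e'}$ for distinct real branches.

At a given point of $X$, choose a real branch minimizing $|Y_\xi|$ and call it the *nearest* branch. Since $\tilde\ell$ is always real, every other branch has $|\tilde\ell-s_\xi|\ge\lambda^{e'}/2$. Therefore
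$$|1/Y_\xi|+|d(1/Y_\xi)|=O(\lambda^{e+1})\quad\text{on all branches except the nearest.}\tag{6}$$

Let $\vartheta(Y)=\pi+2\arctan Y$. Using the principal $\tilde\ell$, put
$$S_0=\tilde\ell+\sum_{\xi\text{ real}}\vartheta(Y_\xi).$$
Write $Y,\vartheta$ for the values on the nearest branch, and put $A=2/(\mu(1+Y^2))$. Then
$$d\vartheta=A\,(d\tilde\ell-ds_\xi)-\frac{2Y}{1+Y^2}\,d\log\mu .$$
Here $|2Y/(1+Y^2)|\le\sqrt\mu\,(1+A)$ and $\sqrt\mu\,d\log\mu=O(\lambda)$. With (a) and (6) we obtain
$$dS_0=(1+A)(d\ell+\text{small}),\qquad S_0\equiv\ell+\vartheta+(C^1\text{-small})\pmod{2\pi}.\tag{7}$$
Where $|\ell|$ exceeds a fixed positive constant, $S_0$ is $C^1$-close to $\ell+2\pi m\,\mathbf 1_{\ell>0}$.

On the collars, use a fixed cutoff to define a function $S$ with
$$S=y\ \text{ for }y\le-3\epsilon,\qquad S=S_0\ \text{ for }|y|\le2\epsilon,\qquad S=y+2\pi m\ \text{ for }y\ge3\epsilon .$$
Then $S-S_0$ is $C^1$-small, and $\partial_yS>0$ by (7). Define $\Pi'$ to be $(\zeta,S)$ over the collars, $c^m\circ\Pi$ over the rest of $\hat D$, and $\Pi$ elsewhere. This is a projection.

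By (7), $dy$ is a bounded combination of $d\zeta$, $dS$ and $d\log t$. Hence
$$\|\cdot\|_{\Pi'}\le C\|\cdot\|_\Pi,\qquad |dS_0|+|d\vartheta|\le C\ \text{ in the metric of }\Pi'.\tag{8}$$
The constant $C$ is independent of the choices listed at the end of Step 2.

### Step 5. Approximating $f^*$

Since $e^{i\vartheta(Y)}=(Y-i)/(Y+i)$, each $R_l(Y)=\tau_l(\vartheta(Y))$ is a real rational function. It vanishes at infinity and has poles only at $\pm i$. By (6), no branch meets these poles. Padding $\rho$ with zeros, put
$$\rho^*=\rho+\sum_{a,l}\rho_a\sum_{\text{all }\xi}\tilde c_{al}\,R_l(Y_\xi).$$

The equations $\xi_0^4=w^2+t^{2M}$ and $\xi_j^4=a_j^{*2}+t^{2M}$ define a free $\mathcal R$-algebra of rank $4^{\nu+1}$. An element with no zero on any branch is invertible, because its norm is. The inner sum is thus the trace of an element of this algebra, and it lies in $\mathcal R$. So $\rho^*$ has coordinates in $\mathcal R_\delta$.

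By (6), the terms from all branches except the nearest are $O(\kappa)$ in $C^1$. By (a), (5) and (8), it follows that $\rho^*$ is $\|\cdot\|_{\Pi'}$-close to $f+E(\cdot,\vartheta)$.

For $|y|\le3\epsilon$, this last expression equals $\mathfrak f(\zeta,y+\vartheta)$. By (7) and (8), it is close to $\mathfrak f(\zeta,S)=f^*\circ\Pi'$. Elsewhere $E(\cdot,\vartheta)$ is $C^1$-small and $f^*\circ\Pi'=f\circ\Pi$. Hence $\|\rho^*-f^*\circ\Pi'\|_{\Pi'}$ is small.

### Step 6. Approximating $G^\delta$

Write $G=G_1+G_2$, with compact supports in $U\setminus D$ and $\Delta_1\times(-\epsilon,2\pi)$ respectively.

The support of $G_1$ is at a positive distance from $D$. So $G_1^\delta\circ\Pi'$ is $C^1$-close to $G_1^\delta\circ\Pi$. By Lemma 3.2, the latter is close to an odd polynomial in $\rho$.

For $G_2$, take an admissible cutoff $\chi_3$, equal to $1$ on $\hat W_1$ and supported in $\{w\circ\varphi>0\}$. Lemma 3.2 gives a smooth $H(v,S)$, odd in $v$ and supported in $\{w(v\otimes v)\ge\text{const}>0\}$, such that
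$$H(f(p),S)=\chi_3(p)\,G_2^\delta(\zeta(p),S).$$
This $H$ is independent of the approximation choices.

The function $G_2^\delta\circ\Pi'$ is supported over $\hat W_1$, and $S=S_0$ over $\hat W$. Hence
$$G_2^\delta\circ\Pi'=H(f\circ\Pi,S_0).$$
By (8), this is $\|\cdot\|_{\Pi'}$-close to $H(\rho,S_0)$.

Now $\kappa$ is fixed. By (c) there is a smooth function $\Sigma$ on $\{w>0\}\subset\mathbb R^{k^2}$ such that $S_0-\Sigma(z)\to0$ in $C^1$ on each set $\{w\ge\text{const}>0\}$. For small $t_0$, therefore, $H(\rho,S_0)$ is close to $H(\rho,\Sigma(\rho\otimes\rho))$. This is a smooth odd function of $\rho$, so it is close to an odd polynomial in $\rho$.

All coordinates of $f'\circ\Pi'$ are now approximated by elements of $\mathcal R_\delta$. Thus $f'$ is a model. ∎

## 5. Adding and removing Hopf bands

Call a fibered link *$\delta$-realizable* if it is the binding of an open book carried by a $\delta$-model that has a nonempty free set, for some pair $j_1,j_2$.

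Let $R>1$, let $I$ be an open interval, and put
$$\Omega=\{|u|<R\}\times I\subset\mathbb C\times\mathbb R,\qquad\gamma(u,\sigma)=u^2-e^{\pm i\sigma}.$$
A *tube* for $g$ is an orientation-preserving embedding $j:\Omega\to S^3$ with $g\circ j\sim\gamma$. A *twin tube* consists of disjoint tubes $j_1$ for $g$ and $j_2$ for $\delta g$, with the same $\Omega$ and $\gamma$.

**Lemma 5.1.** *Let $D\subset\Omega$ be a smooth ball on which $\sigma$ varies by less than $2\pi$. Let $o$ be an interior point with $\gamma(o)=0$. Then $D$ has a contraction chart with $\gamma\circ c\sim\gamma$, and $c(D)$ can be placed in any given neighbourhood of $o$.*

*Proof.* The map $(u,\sigma)\mapsto(u,\gamma)$ identifies $\mathbb C\times\mathbb R/2\pi\mathbb Z$ with the hypersurface $|u^2-w|=1$ in $\mathbb C^2$. Projection along the orbits $(\lambda u,\lambda^2w)$, $\lambda>0$, embeds it in $S^3$, with $\gamma\sim w$.

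A neighbourhood of $D$ misses some point of the circle $w=0$. Stereographic projection from that point embeds the neighbourhood in $\mathbb C\times\mathbb R$, with $\gamma$ a positive multiple of the first coordinate. Let $c$ be a homothety of small ratio centred at $o$.

By the disc theorem, the shell $D\setminus\operatorname{int}c(D)$ is a product. By Smale's theorem on diffeomorphisms of $S^2$, the product structure can be chosen to match its translates under $c$. Extend it periodically. ∎

**Lemma 5.2.** *Let $g$ be an open book with $\delta$-realizable binding. Let $(j_1,j_2)$ be a twin tube and $K\subset\Omega$ a compact set. Then some $\delta$-model carries a map $g'\sim g$ and has a free neighbourhood of $K$.*

*Proof.* We may take $K=\{|u|\le R'\}\times[\sigma_0,\sigma_1]$ with $1<R'<R$. By (T1), some model with a nonempty free set carries a map $\sim g$. Its free set gives two points $p_1,p_2$ off the binding and an orientation-preserving pairing $\iota$ of their neighbourhoods, with $g\circ\iota\sim\delta g$.

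*First suppose $\sigma_1-\sigma_0\le\pi$.* Choose $D$ and $o$ as in Lemma 5.1, with $K\subset\operatorname{int}D\setminus c(D)$ and $\partial D$ transverse to the binding. Then $\arg\gamma$ takes every value on $\partial D$. Choose $q\in\partial D$ with $\arg\gamma(q)=\arg g(p_1)$.

Pages are connected. So a page-preserving diffeomorphism, supported off the binding, moves $p_1,p_2$ to $j_1q,j_2q$. The germs $\iota$ and $j_2j_1^{-1}$ then differ by a germ preserving orientation and $\arg g$. Such a germ is isotopic to the identity through germs of the same kind, so it extends to a page-preserving diffeomorphism supported near $j_2q$.

After transporting the model by these diffeomorphisms, $q$ has a free neighbourhood $U$ for $(j_1,j_2)$. A diffeomorphism supported inside the shell moves $K$ into $(U\cap\partial D)\times(0,2\pi)$. Compose the chart with this diffeomorphism, repeated periodically, and apply Proposition 4.1.

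*In general, induct on $\lceil(\sigma_1-\sigma_0)/\pi\rceil$.* Put $\sigma_*=\sigma_1-\pi$. By induction, $K\cap\{\sigma\le\sigma_*\}$ lies in a free set $U$.

Choose a smooth convex ball $D\subset\Omega\cap\{\sigma_*\le\sigma<\sigma_*+2\pi\}$ that contains $K\cap\{\sigma\ge\sigma_*\}$. We arrange that $K$ meets $\partial D$ only in the interior of a flat bottom face. Choose $o$ beyond $\sigma_1$, and $c(D)$ disjoint from $K$.

A diffeomorphism supported inside the shell compresses $K\cap D$, in the $\sigma$ direction, into a thin layer along the bottom face. This layer lies in $(U\cap\partial D)\times[0,2\pi)$. Change the chart as before and apply Proposition 4.1. ∎

**Proposition 5.3.** *Let $L'$ be obtained from a fibered link $L$ by plumbing two Hopf bands of the same sign along disjoint arcs $a_1,a_2$ in a page. Then $L$ is $\delta$-realizable if and only if $L'$ is.*

*Proof.* Let $g$ be an open book with binding $L$. Place $a_1$ in the page $\arg g=\pi$ and $a_2$ in the page $\arg(\delta g)=\pi$. If $\delta=-1$, we carry $a_2$ there by a monodromy flow fixing the binding.

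**A twin tube around the arcs.** The segment $[-1,1]\times\{0\}$ is a proper arc in the page $\arg\gamma=\pi$. Germs of open books along proper arcs in a page are all isomorphic (see [GG, §1]). So a neighbourhood of the segment embeds around each $a_i$, for either sign in $\gamma$.

To get a tube of any radius, use the flow
$$\dot u=-\beta\gamma/(2u),\qquad\dot\sigma=0.$$
Here $\beta\ge0$ is smooth and vanishes exactly where $\operatorname{dist}(u^2-1,[-1,0])\le\eta$, for a small $\eta$. Since $\dot\gamma=-\beta\gamma$, the flow preserves $\gamma$ up to $\sim$. It fixes the segment and pushes any disc $\{|u|\le R\}\times\{0\}$ close to it. The same then holds for a short cylinder. We obtain a twin tube with $R=8$ around $a_1,a_2$.

**Plumbing.** Let $v=e^{\pm i\sigma}$ and $v_1=e^{\pm i\psi(\sigma)}$. Here $\psi'>0$, with $\psi=\sigma$ near the left end of $I$ and $\psi=\sigma+2\pi$ near the right end. Put
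$$\gamma_1=u^2-v-\chi(|u|)(v_1-v),$$
where $0\le\chi\le1$, $\chi=1$ on $[0,5]$ and $\chi=0$ on $[7,8)$.

The zeros of $\gamma_1$ are regular and lie on $|u|=1$. Its argument has no critical point:

- for $|u|\ge2$, it increases with $\arg u$;
- for $0<|u|\le5$, the map $\gamma_1$ is holomorphic in $u$ with nonzero derivative;
- at $u=0$, it is strictly monotone in $\sigma$.

So replacing $\gamma$ by $\gamma_1$ in both tubes gives an open book $g_1$.

Inside a tube, a page consists of two sheets joined by half-twisted bands. There is one band for each $\sigma$ at which $-v(\sigma)$ has the argument of that page. The replacement inserts a second band of the same sign next to the band with cocore $a_i$. This is the usual picture of Hopf plumbing along $a_i$ [St], and the two signs in $\gamma$ give the two signs of the Hopf band. With the appropriate sign, $g_1$ has binding $L'$.

Suppose $L$ is $\delta$-realizable. By Lemma 5.2 we may assume that the compact support of $\gamma_1-\gamma$ lies in a free set. By (3), $L'$ is $\delta$-realizable.

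**Deplumbing.** In the coordinates $(u,\psi(\sigma))$, the region $|u|<5$ is a twin tube for $g_1$. Inside it, change $v_1$ back to $v$ by the same formula, now with a cutoff equal to $1$ on $[0,2]$ and $0$ beyond $3$. The result is an open book whose oriented binding is $L$. If $L'$ is $\delta$-realizable, apply Lemma 5.2 to this longer twin tube, and then (3). This shows that $L$ is $\delta$-realizable. ∎

## 6. Proof of Theorem A

Let $\approx$ be the equivalence relation on fibered links generated by the double plumbings of Proposition 5.3. By that proposition and Lemma 3.1, it suffices to find in each class a link that is $\delta$-realizable for some $\delta$.

**There are at most four classes.** Fix a sign, and write $L_{a,b,\dots}$ for the result of plumbing along disjoint arcs $a,b,\dots$. Given two arcs $a,a'$, choose small disjoint boundary-parallel arcs $b,b'$ that miss both. Then
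$$L_a\approx L_{a,b,b'}\approx L_{b'}\approx L_{a',b,b'}\approx L_{a'}.$$
Also, plumbing along a small boundary-parallel arc commutes with any given double plumbing.

Hence positive and negative Hopf plumbing induce well-defined operations $P_+,P_-$ on classes. They are commuting involutions. By (T2), every class is one of
$$O,\qquad P_+O,\qquad P_-O,\qquad P_+P_-O,$$
where $O$ is the class of the unknot.

**Four realizable links.** On $S^3\subset\mathbb C^2$ consider
$$g_0=z_1,\qquad g_+=z_1z_2,\qquad g_-=z_1\bar z_2,\qquad g_3=z_1z_2\,\overline{(z_1+z_2)}.$$
Each has $0$ as a regular value and has nonzero weight under a circle action. So each is an open book.

The maps $g_0,g_3$ are odd, and $f=(g,x)$ is a $(-1)$-model. The maps $g_\pm$ are even, and $f=(g,x\otimes x)$ is a $(+1)$-model. Indeed, in each case $f(x/t)$ has coordinates in $\mathcal R_\delta$. A small chart $j_1$ and its antipode $j_2=-j_1$ give a nonempty free set.

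The bindings of $g_0,g_+,g_-$ represent $O,P_+O,P_-O$. Let $L_3$ be the binding of $g_3$. It has three components, and each Hopf plumbing changes the parity of the number of components. So its class is $O$ or $P_+P_-O$.

**The class of $L_3$ is not $O$.** By (T3), the parity of the Hopf invariant is constant on classes. We compute it in the quaternionic frame $(ix,jx,kx)$. For $g_0$ we can use the vector field $V=ix$, whose invariant is $0$.

For $g_3$, the field $V$ is positively transverse to the pages and positively tangent to two components. It is negatively tangent to $C=\{z_1+z_2=0\}$. Take unitary coordinates $(w_1,w_2)$ with $C=\{w_1=0\}$ and arguments $\phi_1,\phi_2$. Near $C$,
$$\arg g_3=-\phi_1+2\phi_2+\text{const}+O(|w_1|).$$
So a field as in (T3) is
$$V'=V-\chi(|w_1|)\,(4\partial_{\phi_1}+2\partial_{\phi_2}),$$
where $\chi$ is a cutoff with small support, equal to $1$ near $0$.

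The field $V'$ is a negative multiple of $V$ exactly on $C$. Near $C$, its component orthogonal to $V$, read in the frame, is to first order a nonzero constant times $w_1w_2$. Thus $C$ is a regular fibre of the associated map $S^3\to S^2$, and a nearby fibre links it once. The Hopf invariant is $\pm1$.

Hence $L_3$ represents $P_+P_-O$. Every class contains a realizable link, so every fibered link is real algebraic. The statement about open books follows from (T1). ∎
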